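\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,longtable,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\rk}{rank}
\newcommand{\POm}{\mathrm{P}\Omega}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ep}{\varepsilon}
\newcommand{\lc}[2]{[#1,#2]^{\sim}}
\newcommand{\claim}[1]{\medskip\textbf{Claim #1:}}
\newcommand{\pf}{\par\textbf{Proof:} }

\title{On the Ore property for orthogonal groups over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

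\begin{document}

\begin{abstract}
We study commutators in the spin group of a quadratic form in $n$ variables over a number field. For $n\geq 334$, or $n\geq 220$ if the form is anisotropic, we show that an element is a single commutator whenever its image $x$ in the orthogonal group satisfies $\rk(1+x)\geq 3$. As applications, we prove that every element of the simple group $\POm$ is a commutator when $n$ is even and the determinant is a square, or when the form is a sum of squares, and we determine all the commutators of $\POm$ when $n$ is odd.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a number field and let $(V,q)$ be a non-degenerate quadratic space over $K$ of dimension $n\geq 5$. The kernel $\Omega(V)$ of the spinor norm on $\SO(V)$ fits into a central extension
$$1\to\{\pm1\}\to\Spin(V)\to\Omega(V)\to 1,$$
and its quotient $\POm(V)$ by the center is a simple group, by a theorem of Kneser \cite{Kne}. A group is said to have the \emph{Ore property} if the equation
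\begin{equation}\label{eq:ore}
yzy^{-1}z^{-1}=x
\end{equation}
can be solved in the group for every $x$. This paper is concerned with equation \eqref{eq:ore} in $\Spin(V)$ and $\POm(V)$.

The name refers to the conjecture, originating in \cite{Ore} and proved in \cite{LOST}, that all non-abelian finite simple groups have this property. For a semisimple algebraic group $G$ over an infinite field $k$, equation \eqref{eq:ore} is known to be solvable in $G(k)$ if
\begin{enumerate}
\item $k$ is algebraically closed (\cite{Ree});
\item $k=\mathbb{R}$ and $G(k)$ is compact (\cite{Got});
\item\label{it:split} $G$ is split, almost simple and simply connected, and $x$ is not central (\cite{Tho} for $\SL_m$ and \cite{EG} in general).
\end{enumerate}
\noindent The problem of extending results like \eqref{it:split} to non-split groups is raised in \cite[\S2.1.1]{KKP} (see also \cite{GKP} for a survey). The proof of \eqref{it:split} rests on a factorization into triangular elements, which has no counterpart in an anisotropic group. Products of commutators in orthogonal groups were studied by Hahn \cite{Hahn} and by Kn\"uppel and Thomsen \cite{KT}. More recently, Avni and Meiri observed (\cite[Remark A.4.10]{AM}) that $n+2$ commutators suffice in the spin groups over number fields that they consider. For anisotropic forms over number fields, we know of no published bound that is independent of $n$.

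In this paper, we show that one commutator is enough in large dimension, apart from the elements closest to $-1$. Assume that $n\geq334$, or that $q$ is anisotropic and $n\geq 220$. Our main result (Theorem \ref{thm:main}) states that, for $x\in\Omega(V)$,
$$\rk(1+x)\geq 3\quad\Longrightarrow\quad\text{both lifts of $x$ are commutators in }\Spin(V).$$
\noindent There is no restriction on $K$, on the signatures of $q$ or on the Jordan form of $x$.

The proof begins with Wonenburger's theorem \cite{Won} that $x$ is a product of two involutions. If these are conjugate, then $x$ is a commutator in $\Or(V)$. For a well-chosen factorization, the obstruction to their conjugacy is a quaternion class (Section \ref{sec:obs}). We remove this class by multiplying both involutions by the same two reflections, which we find by solving a system of norm equations and applying the Hasse principle for intersections of two quadrics (Section \ref{sec:remove}). The resulting solution of \eqref{eq:ore} can then be moved into the spin group (Section \ref{sec:lift}).

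We apply the theorem to the Ore property in Section \ref{sec:appl}. Under the same assumption on $n$, we show (Theorem \ref{thm:ore}) that $\POm(V)$ has the Ore property if $n$ is even and $\det q$ is a square. It also has this property whenever
\begin{equation}\tag{S}\label{S}
q\text{ has Witt index }\lfloor n/2\rfloor\text{ at every finite place }v\nmid 2\text{ such that }-1\in K_v^{*2}.
\end{equation}
\noindent This covers the sums of squares, and so the simple groups of rational rotations (Corollary \ref{cor:sos}). For odd $n$, condition \eqref{S} is also necessary, and we obtain a complete list of the commutators (Theorem \ref{thm:odd}).

Two questions about the simple groups are left aside. We do not treat small $n$, and our bounds are not meant to be optimal. Moreover, if $n$ is even, $\det q$ is not a square and \eqref{S} fails, we do not decide which elements with $\rk(1+x)=2$ are commutators.

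\subsection*{Notation}

For a place $v$ of $K$ and a $K$-vector space $U$, we set $U_v=U\otimes K_v$. The bilinear form of a quadratic form $f$ is written $f(u,u')$, with $f(u,u)=f(u)$. Orthogonality refers to $q$ unless another form is named. An involution is an element of $\Or(V)$ whose square is $1$. We also use the notation:

\begin{longtable}{p{1.7cm} p{13cm}}
$[y,z]$ & the commutator $yzy^{-1}z^{-1}$\\
$r_u$ & the reflection in an anisotropic vector $u$\\
$\theta$ & the spinor norm, with $\theta(r_u)=q(u)K^{*2}$\\
$V^\sigma_\pm$ & the $\pm1$-eigenspace of an involution $\sigma$\\
$\pi^\sigma_\pm$ & the projection $(1\pm\sigma)/2$\\
$\rho_\pm$ & the rank of $1\pm x$, for the isometry $x$ under consideration\\
$(a,b)$ & the class of a quaternion algebra in $\Br(K)$, written additively\\
$a\gg0$ & $a\in K^*$ is positive at every real place
\end{longtable}

\noindent We freely use weak approximation for vector spaces and Grassmannians, as well as the following classical facts (see \cite[\S66 and \S101]{OM}).
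\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} A Witt class in $I^2(K)$ whose signatures all vanish is determined by its Clifford invariant.
\item\label{F2} A non-degenerate form of dimension $m$ is represented by a non-degenerate form of dimension at least $m+3$ as soon as it is represented at all real places.
\item\label{F3} If $U$ is non-degenerate and $\dim U\geq3$, then $\theta(\SO(U))$ consists of the classes that are positive at every real place where $U$ is definite.
\end{enumerate}

\section{Lifting commutators to the spin group}\label{sec:lift}

In this section we give a condition under which a solution of \eqref{eq:ore} in $\Or(V)$ yields solutions in $\Spin(V)$. The Clifford group is a central extension of $\Or(V)$ by $K^*$, in which $r_u$ is lifted by $u$. For $y,z\in\Or(V)$, the commutator of two lifts is an element $\lc{y}{z}\in\Spin(V)$ that does not depend on the lifts, and this construction is a morphism of varieties. If $h$ commutes with $y$ and $c$ commutes with $z$, then $\lc{y}{h},\lc{c}{z}\in\{\pm1\}$ and
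\begin{equation}\label{eq:moves}
\lc{y}{zh}=\lc{y}{z}\,\lc{y}{h},\qquad \lc{yc}{z}=\lc{y}{z}\,\lc{c}{z}.
\end{equation}
\noindent A lift of $y$ conjugates a vector $u$ to $\det(y)\,yu$. Hence, for anisotropic $u$,
\begin{equation}\label{eq:sign}
yu=\pm u\quad\Longrightarrow\quad\lc{y}{r_u}=\pm\det y.
\end{equation}

\begin{definition}\label{def:flex}
A pair $(y,z)$ of elements of $\Or(V)$ is \emph{flexible} if there are mutually orthogonal non-degenerate subspaces $\Lambda,B_+,B_-$, each of dimension at least $3$, such that
\begin{enumerate}[label=(\alph*)]
\item $z=1$ on $\Lambda$ and $y=\pm1$ on $B_\pm$;
\item\label{flexb} for each real place $v$ where $V$ is indefinite, there is a sign $\ep$ such that $B_\ep$ is indefinite at $v$ and is not orthogonal to $zB_\ep$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:lift}
If $(y,z)$ is flexible, then both lifts of $[y,z]$ are commutators in $\Spin(V)$.
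\end{proposition}

\begin{proof}
Fix a lift $\widetilde x$ of $[y,z]$. The group $\Or(B_+)\times\Or(B_-)$ commutes with $y$ and fixes $\Lambda$ pointwise. Multiplying $z$ on the right by one of its elements therefore preserves both flexibility and the value of $[y,z]$. Put $H=\SO(B_+)\times\SO(B_-)$.

\claim{1} We may assume that $z\in\Omega(V)$ and $\lc{y}{z}=\widetilde x$.

\pf Using a reflection of $B_+$, we arrange that $\det z=1$. By \eqref{eq:moves} and \eqref{eq:sign}, multiplying $z$ by $r_{u_+}r_{u_-}$ with $u_\pm\in B_\pm$ changes the sign of $\lc{y}{z}$, whereas the elements of $H$ leave it unchanged. Finally, $\theta(H)=\theta(\SO(V))$ by \ref{F3} and \ref{flexb}.

\claim{2} We may further assume that $z$ has a simple real eigenvalue different from $\pm1$ at each real place where $V$ is indefinite.

\pf Let $v$ and $\ep$ be as in \ref{flexb}. The real isotropic vectors of $(B_\ep)_v$ are Zariski dense in an irreducible quadric that spans this space. So there are isotropic $\xi,\xi'\in(B_\ep)_v$ with $q(\xi,\xi')=1$ and $q(z\xi,\xi')\neq0$. For $s>0$, let $h_s$ multiply $\xi$ by $s$ and $\xi'$ by $s^{-1}$, and fix their orthogonal complement. As $s\to\infty$, the operator $s^{-1}zh_s$ tends to $u\mapsto q(u,\xi')z\xi$, which has rank one and non-zero trace. Thus $zh_s$ has the required eigenvalue for large $s$, and this is an open condition. Now $h_s$ is the square of a Cayley transform $(1+X)(1-X)^{-1}$ with $X\in\operatorname{Lie}(H)_v$. Approximating these $X$ simultaneously, we find $h\in H$ such that $zh^2$ has the required property. This change preserves Claim 1.

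\claim{3} There is an element $c\in\Or(V)$ commuting with $z$ such that $yc\in\Omega(V)$ and $\lc{c}{z}=1$.

\pf By \eqref{eq:sign}, $\lc{c}{z}=1$ for all $c\in\Or(\Lambda)$. The same is true if $c$ is the Cayley transform of a skew-adjoint map $X$ commuting with $z$, because these $c$ lie on an irreducible variety containing $1$.

Let $v$ be a real place where $V$ is indefinite, and let $s$ be the eigenvalue of Claim 2. The eigenvectors of $z$ for $s$ and $s^{-1}$ span a hyperbolic plane. Let $X$ act on them by $2$ and $-2$, and by $0$ on their orthogonal complement. Its Cayley transform has spinor norm $-3$. Approximating either this $X$ or $0$ at each such place, we obtain Cayley transforms over $K$ whose spinor norms have any prescribed signs at these places.

We now multiply $y$ by a reflection of $\Lambda$, if necessary, to make its determinant $1$. We then multiply by a Cayley transform to make its spinor norm totally positive. By \ref{F3}, an element of $\SO(\Lambda)$ makes the spinor norm trivial.

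\medskip
The elements $yc$ and $z$ lift to $\Spin(V)$, and $\lc{yc}{z}=\widetilde x$ by \eqref{eq:moves}.
\end{proof}

\section{The obstruction attached to a pair of involutions}\label{sec:obs}

In this section we write $x\in\Omega(V)$ as a product of two involutions that are conjugate at all archimedean places. We then describe the vectors that will compensate for the remaining obstruction. For $\eta=\pm1$, we denote by $V^{(\eta)}$ the generalized $\eta$-eigenspace of $x$.

We call a decomposition $N=N_+\perp N_-$ of a non-degenerate space a \emph{halving} if the dimensions of $N_+$ and $N_-$ differ by at most one and, at every real place, the same is true of their positive indices and of their negative indices. By weak approximation, halvings exist, and the signatures of $N_+$ can be chosen independently at the real places among those allowed by $\dim N_+$.

\begin{definition}
A factorization $x=\sigma\tau$ into involutions is \emph{balanced} if
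\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} $V^\sigma_+$ and $V^\tau_+$ have the same dimension, determinant and signatures;
\item\label{B2} $\sigma$ has trace $0$ on $V^{(-1)}$ and trace $0$ or $1$ on $V^{(1)}$;
\item\label{B3} at each real place where $V$ is indefinite, one of $V^\sigma_+,V^\sigma_-$ is indefinite;
\item\label{B4} for $\eta=\pm1$, there is a non-degenerate $\sigma$-stable subspace $N\subset\ker(x-\eta)$, of dimension at least $n-2\rk(x-\eta)$, such that the spaces $N_\pm=N\cap V^\sigma_\pm$ form a halving.
\end{enumerate}
\end{definition}

The construction below is a refinement of the one in \cite{Won}.

\begin{proposition}\label{prop:bal}
Let $n\geq9$ and $x\in\Omega(V)$. Suppose that at most two sizes occur an odd number of times among the Jordan blocks of $x$ on $V^{(-1)}$. Then $x$ has a balanced factorization.
\end{proposition}

\begin{proof}
Write $V=V^{(1)}\perp V^{(-1)}\perp V'$. On each summand we construct an involution $\sigma$ with $\sigma x\sigma=x^{-1}$, and we put $\tau=\sigma x$.

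On $V^{(\eta)}$ we have $\eta x=\exp X$ with $X$ nilpotent and skew-adjoint. The Jacobson--Morozov theorem gives an orthogonal decomposition of $V^{(\eta)}$ into spaces $M_k\otimes S_k$ (see \cite[Chapter IV]{SS}). Here $X$ acts on $S_k$ as one Jordan block, with basis $s,Xs,\dots,X^{k-1}s$, and $X^is$ pairs only with $X^{k-1-i}s$. The forms on $M_k$ and $S_k$ are symmetric for odd $k$ and alternating for even $k$. We let $\sigma$ multiply $X^is$ by $(-1)^i$, and act by $\pm1$ on the summands of a decomposition $M_k=M_{k,+}\oplus M_{k,-}$. Then $\tau=\exp(-X/2)\,\eta\sigma\exp(X/2)$ is conjugate to $\eta\sigma$.

For even $k$, take $M_{k,\pm}$ to be Lagrangians. Then $\sigma$ is an isometry of $M_k\otimes S_k$ of trace zero. It preserves the Lagrangian given by the indices $i\geq k/2$, so its two eigenspaces are hyperbolic of equal dimension. For odd $k$, scale the forms so that the $+1$-eigenspace of $S_k$ is isometric to the orthogonal sum of the $-1$-eigenspace and $\langle1\rangle$, and take a halving of $M_k$. As $k$ runs over the indices with $\dim M_k$ odd, let $\dim M_{k,+}-\dim M_{k,-}$ take the values $1,-1,1,\dots$ in turn. Since $\dim V^{(-1)}$ is even, \ref{B2} holds. Condition \ref{B4} holds with $N=M_1\otimes S_1$. In the Grothendieck--Witt group, $V^{(1)}$ contributes nothing to $[V^\sigma_+]-[V^\tau_+]$, and $V^{(-1)}$ contributes
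\begin{equation}\label{eq:contr}
\sum_{k\text{ odd}}\big([M_{k,+}]-[M_{k,-}]\big).
\end{equation}

The space $V'$ is an orthogonal sum of non-degenerate cyclic modules $K[x]w$ (see \cite{Mil,Won}). On such a module we set $\sigma(p(x)w)=p(x^{-1})w$. Let $c=(x+x^{-1})/2$. The fixed space of $\sigma$ is $K[c]w$, and we call $\varphi$ the restriction of $q$ to it. The fixed space of $\tau$ is $(1+x^{-1})K[c]w$, and it carries the form $\varphi(2(1+c)u,u)$.

At a real place, decompose $K[c]w$ according to the roots of the minimal polynomial of $c$. Each component is cyclic. So $\varphi$ has signature $\pm1$ on the component of a real root $\gamma$ of odd multiplicity, and signature $0$ on the other components. Replacing $w$ by another generator $h(x)w$ multiplies $\varphi$ by $h(x)h(x^{-1})$. If $|\gamma|>1$, then $\gamma$ comes from two distinct real eigenvalues of $x$. By weak approximation on $h$, we can therefore prescribe the signs at all such roots and all real places independently.

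Now fix a real place $v$, and let $D_v$ be the negative index of $V^\sigma_+$ minus that of $V^\tau_+$. It is the sum of the following terms.
\begin{itemize}
\item The odd-dimensional $M_k$ in \eqref{eq:contr}, of which there are none or two, contribute $0$ or $\pm1$ in total.
\item An even-dimensional $M_k$ in \eqref{eq:contr} contributes $0$ if its negative index is even. Otherwise it contributes $\pm1$, with a sign that we may choose.
\item Each root $\gamma<-1$ of odd multiplicity in a cyclic summand contributes $\pm1$, with a sign that we may choose.
\end{itemize}
\noindent We choose the signs so that $|D_v|\leq1$. The spaces $V^\sigma_+$ and $V^\tau_+$ have the same dimension. They also have the same determinant, because $\det V^\sigma_-\cdot\det V^\tau_-=\theta(x)=1$. Hence $D_v$ is even, so $D_v=0$ and \ref{B1} holds.

Finally, if the cyclic summands provide two or more roots $\gamma>1$ of odd multiplicity at $v$, we choose their signs to be not all equal. Suppose that \ref{B3} fails at $v$. Then the form $q(\sigma u,u)$ is definite. It is isotropic on every non-zero $M_k\otimes S_k$ with $k\geq2$, and indefinite on $M_1$ if $\dim M_1\geq3$. So $\dim V^{(\pm1)}\leq2$. On a cyclic summand it is the orthogonal sum of $\varphi(u,u)$ and $\varphi((c^2-1)u,u)$. So all the roots $\gamma$ are real and simple, satisfy $|\gamma|>1$ and carry the same sign. There is then at most one root $\gamma>1$ by our choice, and at most one root $\gamma<-1$ because $D_v=0$. This gives $n\leq8$, a contradiction.
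\end{proof}

\begin{definition}
Suppose that $\sigma,\tau$ satisfy \ref{B1}. The \emph{obstruction} $\delta\in\Br(K)$ of the pair $(\sigma,\tau)$ is the Clifford invariant of the Witt class $[V^\sigma_+]-[V^\tau_+]\in I^2(K)$.
\end{definition}

The class $\delta$ is trivial at the real places. By \ref{F1}, it vanishes if and only if $\sigma$ and $\tau$ are conjugate in $\Or(V)$. From now on we use the quadratic forms
$$f=q\circ\pi^\sigma_+,\qquad g=q\circ\pi^\tau_+,\qquad \Delta=f-g,\qquad\Sigma=f+g-q.$$

\begin{lemma}\label{lem:forms}
Let $x=\sigma\tau$ be balanced.
\begin{enumerate}[label=(\roman*)]
\item\label{forms1} The radical of $\Delta$ is $\ker(1-x)$, and its non-degenerate part has Witt class $[V^\sigma_+]-[V^\tau_+]$. The radical of $\Sigma$ is $\ker(1+x)$, and its non-degenerate part has Witt class $[V^\sigma_+]-[V^\tau_-]$.
\item\label{forms2} The pairing $q\colon V^\sigma_\ep\times V^\tau_\ep\to K$ has rank $\lceil\rho_+/2\rceil$ for $\ep=+$ and $\lfloor\rho_+/2\rfloor$ for $\ep=-$.
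\item\label{forms3} For $\alpha,\beta\in K$, the forms $q-\alpha\Delta$ and $f-\beta q-\alpha\Delta$ have rank at least $\min((n-1)/2,\rho_+)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{forms1} The form $\Delta$ is given by the self-adjoint operator $(\sigma-\tau)/2$, whose kernel is $\ker(1-x)$. It is the pull-back of $q\perp-q$ under the map $(\pi^\sigma_+,\pi^\tau_+)\colon V\to V^\sigma_+\oplus V^\tau_+$. The orthogonal complement of the image is the totally isotropic space $\{(u,u)\mid u\in V^\sigma_+\cap V^\tau_+\}$. This gives the Witt class. For $\Sigma$, replace $\tau$ by $-\tau$.

\ref{forms2} The two kernels of the pairing are $V^\sigma_\ep\cap V^\tau_{-\ep}$ and $V^\tau_\ep\cap V^\sigma_{-\ep}$. They have equal dimension by \ref{B1}, and their direct sum is the $\sigma$-stable space $\ker(1+x)$. So the rank is $\dim V^\sigma_\ep-(n-\rho_+)/2$. By \ref{B2}, $\dim V^\sigma_+=\lceil n/2\rceil$.

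\ref{forms3} Up to a scalar, each of these forms is given by an operator $s\sigma+t\tau-b$, where $b\neq0$ or $s+t=1$. Suppose that $b\neq0$, and consider the composition factors of $V\otimes\overline K$ under the dihedral group $\langle\sigma,\tau\rangle$. On a two-dimensional factor, $s\sigma+t\tau$ has trace zero. The one-dimensional factors are those of the spaces $V^{(\eta)}$, and on them $s\sigma+t\tau$ acts as $(s+\eta t)\sigma$. By \ref{B2}, the eigenvalue $b$ therefore has multiplicity at most $(n+1)/2$. If $b=0$, the kernel is $\ker(s+tx)$ with $s+t=1$. This space is either $\ker(1+x)$ or of dimension at most $n/2$.
\end{proof}

\begin{definition}\label{def:corr}
A \emph{correcting pair} for $(\sigma,\tau)$ consists of vectors $w_1,w_2$, orthogonal for each of $q,f,g$, such that
\begin{equation}\label{eq:gram}
\begin{aligned}
q(w_1)&=a,& f(w_1)&=a\beta_1,& g(w_1)&=a\beta_2,\\
q(w_2)&=\lambda a,\quad& f(w_2)&=\lambda a\beta_2,\quad& g(w_2)&=\lambda a\beta_1,
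\end{aligned}
\end{equation}
\noindent where $a\in K^*$, $\lambda\gg0$ and $\beta_1,\beta_2\in K\setminus\{0,1\}$ satisfy
\begin{equation}\label{eq:symb}
(\lambda,\beta_1)=(\lambda,\beta_1-1)=\delta,\qquad(\lambda,\beta_2)=(\lambda,\beta_2-1)=0.
\end{equation}
\end{definition}

\begin{proposition}\label{prop:corr}
Let $\sigma,\tau$ be involutions satisfying \ref{B1}. Suppose that $W$ is the span of a correcting pair, or that $W=0$ and $\delta=0$. Let $\Lambda$ be a $3$-dimensional subspace, orthogonal to $W$ for $q,f,g$, on which $f=g$ and on which $q$, $f$ and $q-f$ are non-degenerate. Put
$$B_\pm=V^\sigma_\pm\cap(W+\Lambda)^\perp,\qquad B'_\pm=V^\tau_\pm\cap(W+\Lambda)^\perp.$$
\noindent Then these spaces are non-degenerate, and there are $y,z\in\Or(V)$ with $[y,z]=\sigma\tau$ such that $y=\pm1$ on $B_\pm$, $z=1$ on $\Lambda$ and $zB_\pm=B'_\pm$.
\end{proposition}

\begin{proof}
We treat the case $W\neq0$. The other case is obtained by omitting the $w_i$ throughout. Set
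$$y=\sigma r_{w_1}r_{w_2},\qquad y'=\tau r_{w_1}r_{w_2}.$$
\noindent As $yy'^{-1}=\sigma\tau$, we need an isometry $z$ conjugating $y$ to $y'$. Let $P_i$ be the span of $w_i,\sigma w_i$, and let $P_i'$ be the span of $w_i,\tau w_i$. The hypotheses give decompositions
$$V=P_1\perp P_2\perp\pi^\sigma_+\Lambda\perp\pi^\sigma_-\Lambda\perp B_+\perp B_-=P'_2\perp P'_1\perp\pi^\tau_+\Lambda\perp\pi^\tau_-\Lambda\perp B'_+\perp B'_-,$$
\noindent stable under $y$ and $y'$, respectively. On the last four summands, $y=\sigma$ and $y'=\tau$. We define $z$ summand by summand.

The restrictions of $y$ to $P_1$ and of $y'$ to $P_2'$ are rotations with the same trace $2-4\beta_1\neq\pm2$. We have $P_1\cong a\langle\beta_1,1-\beta_1\rangle$ and $P'_2\cong\lambda a\langle\beta_1,1-\beta_1\rangle$. These planes are isometric, since $(\lambda,\beta_1(\beta_1-1))=0$ by \eqref{eq:symb}. Choose $u\in P_2'$ with $q(u)=a$. Then $w_1\mapsto u$, $yw_1\mapsto y'u$ is an isometry intertwining the two rotations. The planes $P_2$ and $P_1'$ are matched in the same way.

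Next, put $z(\pi^\sigma_\pm u)=\pi^\tau_\pm u$ for $u\in\Lambda$. This is an isometry because $f=g$ on $\Lambda$, and it fixes $\Lambda$ pointwise. Finally, in the Witt ring,
$$[B_+]-[B'_+]=[V^\sigma_+]-[V^\tau_+]-a\langle1,-\lambda\rangle\otimes\langle\beta_1,-\beta_2\rangle.$$
\noindent This class lies in $I^2(K)$, its signatures vanish, and its Clifford invariant is $\delta-(\lambda,\beta_1\beta_2)=0$. Hence $B_+\cong B_+'$ by \ref{F1}, and $B_-\cong B'_-$ by Witt cancellation.
\end{proof}

\section{Removing the obstruction}\label{sec:remove}

In this section we construct correcting pairs and prove the main theorem. We need two approximation lemmas. The first one solves the norm conditions \eqref{eq:symb}.

\begin{lemma}\label{lem:beta}
Let $\delta\in\Br(K)[2]$ be trivial at the real places. Let $\lambda\gg0$ be a non-square at every place where $\delta$ is non-trivial. Then the pairs $(\beta_1,\beta_2)$ satisfying \eqref{eq:symb} are dense in $\prod_{v\mid\infty}(K_v\times K_v)$.
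\end{lemma}

\begin{proof}
It suffices to treat $\beta_1$, since $\beta_2$ corresponds to the case $\delta=0$. The algebra $K[T]/(T^2-\lambda)$ splits $\delta$, so $\delta=(\lambda,t)$ for some $t\in K^*$. Let $\nu$ be the norm form of this algebra. The affine quadric $t\nu(u)-t\nu(u')=1$ is defined by a hyperbolic form in four variables, so it satisfies weak approximation. At a general rational point, $\beta_1=t\nu(u)$ has the required symbols. Moreover, $\nu$ is surjective at each archimedean place.
\end{proof}

\begin{lemma}\label{lem:two}
Let $F_1,F_2$ be polynomials of degree $2$ on an affine space $A$ over $K$. Suppose that every non-trivial $\overline K$-linear combination of their quadratic parts has rank at least $10$. For each $v\mid\infty$, let $m_v\in A(K_v)$ be a common zero at which $dF_1,dF_2$ are independent. Then there are common zeros in $A(K)$ arbitrarily close to all the $m_v$.
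\end{lemma}

\begin{proof}
We use two known results. A smooth complete intersection of two quadrics in $\mathbb P^8_K$ has points at all finite places (\cite{Dem}), and it satisfies the Hasse principle and weak approximation (\cite{CSS}).

Let $Y$ be the projective scheme defined by the homogenized polynomials. The locus where their gradients are dependent is the union of the kernels of the forms in their pencil, so it has codimension at least $9$. By Bertini's theorem, a general linear subspace $L\cong\mathbb P^8$ meets $Y$ in a smooth complete intersection. Choose such an $L$ over $K$ which, for each $v\mid\infty$, is close to a subspace meeting $Y$ transversally at $m_v$. Then $L\cap Y$ has a $K_v$-point close to $m_v$, and the quoted results apply.
\end{proof}

\begin{proposition}\label{prop:large}
Let $n\geq220$ and let $x=\sigma\tau$ be balanced with $\rho_+\geq89$. Then $x$ is the commutator of a flexible pair.
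\end{proposition}

\begin{proof}
If $\delta\neq0$, choose $\lambda$ as in Lemma \ref{lem:beta} and write $\delta=(\lambda,t)$. By \ref{F1} and Lemma \ref{lem:forms}\ref{forms1}, the anisotropic part of $\Delta$ is $\langle1,-\lambda\rangle\otimes\langle1,-t\rangle$. So there are vectors $e_1,e_2$ with
$$\Delta(e_1)=1,\qquad\Delta(e_2)=-\lambda,\qquad\Delta(e_1,e_2)=0.$$
\noindent If $\delta=0$, put $e_1=e_2=0$. In both cases, $\Delta$ contains an orthogonal sum of at least $(\rho_--4)/2$ hyperbolic planes.

\claim{1} There are vectors $u_1,\dots,u_{15}$, pairwise orthogonal for $q,f,g$ and $\Delta$-orthogonal to $e_1,e_2$, such that $\Delta(u_i)=0$, $q(u_i)\neq0$ and the ratios $f(u_i)/q(u_i)$ are distinct and different from $0,1$.

\pf Suppose that $\rho_-\leq95$. By \ref{B4}, the radical of $\Delta$ contains non-degenerate spaces $N_\pm\subset V^\sigma_\pm$ of dimension at least $15$. Take $u_i=n_i^++t_in_i^-$, where the $n_i^\pm$ belong to orthogonal bases of $N_\pm$ and the $t_i\in K$ are general.

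Suppose that $\rho_-\geq96$ and that $u_1,\dots,u_j$ have been found, with $j\leq14$. The orthogonality conditions on $u_{j+1}$ define a subspace $U$ of codimension at most $2+3j\leq44$. Since $\Delta$ contains $46$ hyperbolic planes, its restriction to $U$ contains two. So the quadric $\Delta=0$ in $U$ is geometrically irreducible, and its rational points are Zariski dense. We must avoid the zeros of finitely many forms $Q$, each equal to $q$ or to some $f-\beta q$. If such a $Q$ vanished on the quadric, then $Q-\alpha\Delta$ would vanish on $U$ for some $\alpha\in K$. It would then have rank at most $88$, contrary to Lemma \ref{lem:forms}\ref{forms3}.

\medskip
Let $M$ be the span of the $u_i$. It is totally isotropic for $\Delta$, and the forms $q,f,q-f$ are non-degenerate on it. Every non-trivial combination of $q$ and $f$, over any extension of $K$, has rank at least $14$ on $M$. For each real place $v$ where $V$ is indefinite, use \ref{B3} to fix a sign $\ep(v)$ and a hyperbolic plane $H_v\subset(V^\sigma_{\ep(v)})_v$. Put $H_v=0$ at the other archimedean places. If $\delta=0$, we set $W=0$ and pass directly to Claim 4.

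\claim{2} For each $v\mid\infty$ there are $\beta_v\in K_v\setminus\{0,1\}$, $\kappa_v=\pm1$ and $m_1,m_2\in M_v\cap H_v^\perp$ with
$$q(m_1)=\kappa_v,\quad q(m_2)=\lambda\kappa_v,\quad f(m_i)=\beta_vq(m_i),\quad q(m_1,m_2)=f(m_1,m_2)=0,$$
\noindent such that the four linear forms $q(m_i,\cdot),f(m_i,\cdot)$ are independent on $M_v$.

\pf Let $v$ be real. Eight of the numbers $q(u_i)$ have the same sign $\kappa_v$. In the span of these eight vectors, choose a $6$-dimensional subspace orthogonal to $H_v$. As $q$ is definite on it, it has a basis $p_1,\dots,p_6$ orthogonal for $q$ and $f$. Order the basis so that the ratios $\mu_i=f(p_i)/q(p_i)$ are non-decreasing. Each form $f-\mu q$ has rank at least $7-4=3$ on this subspace, so $\mu_2<\mu_5$. Take $\beta_v\neq0,1$ strictly between $\mu_2$ and $\mu_5$. We can then solve the equations with $m_1$ a combination of $p_1,p_5$ and $m_2$ a combination of $p_2,p_6$. All four coefficients are non-zero, which gives the independence. If $v$ is complex, use $p_i=u_i$, $\kappa_v=1$ and a general $\beta_v$.

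\claim{3} There is a correcting pair $w_i\in e_i+M$, with span $W$, such that $V^\sigma_{\ep(v)}\cap W^\perp$ is indefinite at each real place $v$ where $V$ is indefinite.

\pf By Lemma \ref{lem:beta}, choose distinct $\beta_1,\beta_2$ satisfying \eqref{eq:symb}, both close to $\beta_v$ for all $v\mid\infty$, such that $a=(\beta_1-\beta_2)^{-1}$ has sign $\kappa_v$ at each real place. For any $w_i\in e_i+M$ we have
$$\Delta(w_1)=a(\beta_1-\beta_2),\qquad\Delta(w_2)=\lambda a(\beta_2-\beta_1),\qquad\Delta(w_1,w_2)=0.$$
\noindent So only the six equations of Definition \ref{def:corr} that involve $q$ and $f$ have to be solved.

For $v\mid\infty$, let $s\in K_v$ be a square root of the small number $\kappa_v/a$. In terms of the vectors $w_i'=sw_i\in se_i+M_v$, the equations read
$$q(w_1')=\kappa_v,\quad f(w_1')=\kappa_v\beta_1,\quad q(w_2')=\lambda\kappa_v,\quad f(w_2')=\lambda\kappa_v\beta_2,\quad q(w_1',w_2')=f(w_1',w_2')=0.$$
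\noindent For $s=0$ and $\beta_1=\beta_2=\beta_v$, Claim 2 provides a solution $(m_1,m_2)$ at which the six differentials are independent. If $\beta_1,\beta_2$ are close enough to $\beta_v$, the implicit function theorem gives a solution close to $(m_1,m_2)$.

Apply Lemma \ref{lem:two} to the first two equations on $e_1+M$. This gives a rational $w_1$ approximating the local solutions. The conditions $q(w_1,w_2)=f(w_1,w_2)=0$ now define an affine subspace of codimension $2$ in $e_2+M$. On it, the pencil of quadratic parts of the two remaining equations has ranks at least $14-4=10$. By the independence in Claim 2, these equations still have non-singular local solutions near the previous ones. A second application of Lemma \ref{lem:two} gives $w_2$.

At an indefinite place $v$, the vectors $sw_i$ are close to the $m_i$. The projections $\pi^\sigma_{\ep(v)}m_i$ are orthogonal and anisotropic, and hence independent. So $(V^\sigma_{\ep(v)}\cap W^\perp)_v$ is close to the subspace of $(V^\sigma_{\ep(v)})_v$ orthogonal to $m_1,m_2$, which contains $H_v$. It is therefore indefinite.

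\claim{4} There is a subspace $\Lambda$ as in Proposition \ref{prop:corr} such that $B_{\ep(v)}$ is indefinite at each real place $v$ where $V$ is indefinite.

\pf Let $M'\subset M$ be the subspace orthogonal to $W$ for $q$ and $f$, and hence also for $g$. It has codimension at most $4$, so $q,f,q-f$ are non-degenerate on a general $3$-dimensional subspace of $M'$. For each $v$ in question, choose a hyperbolic plane in $(V^\sigma_{\ep(v)}\cap W^\perp)_v$. The vectors of $M'_v$ orthogonal to it form a subspace of codimension at most $6$ in $M_v$. The form $q\circ\pi^\sigma_{\ep(v)}$, which is $f$ or $q-f$, has rank at least $15-12=3$ there. Choose a $3$-dimensional subspace $\Lambda_v$ of it on which this form is non-degenerate. A general $\Lambda\subset M'$ close to all the $\Lambda_v$ has the required property, as in Claim 3.

\medskip
Let $y,z$ be given by Proposition \ref{prop:corr}. The spaces $B_\ep$ and $zB_\ep=B'_\ep$ have codimension at most $5$ in $V^\sigma_\ep$ and $V^\tau_\ep$. The pairing between the latter spaces has rank at least $44$, by Lemma \ref{lem:forms}\ref{forms2}. So $B_\ep$ is not orthogonal to $zB_\ep$, and $(y,z)$ is flexible.
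\end{proof}

We now turn to balanced factorizations with $n\geq220$ and $\rho_+\leq88$. Let $N=N_+\perp N_-\subset\ker(1+x)$ be given by \ref{B4}. Then $\dim N\geq44$, and $\sigma=-\tau=\pm1$ on $N_\pm$. Choose $\kappa\in K^*$ whose sign, at each real place, occurs at least $22$ times in a diagonalization of $N$. This sign occurs at least $11$ times in each of $N_\pm$. We call a non-degenerate form \emph{$\kappa$-definite} if its multiple by $\kappa$ is positive definite at every real place. By \ref{F2} and a count of signs,
\begin{enumerate}[label=(N\arabic*)]
\item\label{N1} each of $N_\pm$ represents every $\kappa$-definite form of dimension $5$;
\item\label{N2} the orthogonal complement of a $5$-dimensional $\kappa$-definite subspace of $V^\sigma_\ep$ is indefinite wherever $V^\sigma_\ep$ is.
\end{enumerate}

\begin{proposition}\label{prop:small}
Let $n\geq220$ and let $x=\sigma\tau$ be balanced with $3\leq\rho_+\leq88$. Then $x$ is the commutator of a flexible pair.
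\end{proposition}

\begin{proof}
The restriction of $\Sigma$ to $N^\perp$ has rank $\rho_+\geq3$. At a real place it contains a definite plane. At a finite place it contains a plane of non-square determinant, because a non-degenerate ternary form represents more than one square class. By weak approximation, there are $\Sigma$-orthogonal vectors $e_1,e_2\in N^\perp$ with $\Sigma(e_1)=d\neq0$ and $\Sigma(e_2)=\lambda d$, where $\lambda$ is as in Lemma \ref{lem:beta}.

Choose $\beta_1,\beta_2$ satisfying \eqref{eq:symb}, close to $1/2$ at every archimedean place, such that $a=d/(\beta_1+\beta_2-1)$ is defined and $a\kappa\gg0$. Since $a$ is large at these places, the symmetric matrices
\begin{align*}
G_+&=\operatorname{diag}(a\beta_1,\lambda a\beta_2)-\big(f(e_i,e_j)\big),\\
G_-&=\operatorname{diag}(a(1-\beta_1),\lambda a(1-\beta_2))-\big((q-f)(e_i,e_j)\big)
\end{align*}
\noindent are $\kappa$-definite. By \ref{N1}, there are vectors $n_1^\pm,\dots,n_5^\pm\in N_\pm$ with Gram matrix $G_\pm\perp\langle\kappa,\kappa,\kappa\rangle$. Put $w_i=e_i+n_i^++n_i^-$ for $i=1,2$, and let $\Lambda$ be spanned by the vectors $n_i^++n_i^-$ for $i=3,4,5$.

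By construction, $q$ and $f$ have the Gram matrices on $w_1,w_2$ required by Definition \ref{def:corr}. So does $g=\Sigma+q-f$, because $N$ lies in the radical of $\Sigma$. Moreover, $\Lambda$ is orthogonal to the $w_i$ for all three forms, and $f=g=q/2$ on $\Lambda$. Let $y,z$ be given by Proposition \ref{prop:corr}. By \ref{B3} and \ref{N2}, one of $B_\pm$ is indefinite at each real place where $V$ is.

It remains to show that $B_\ep$ is not orthogonal to $B'_\ep$. By Lemma \ref{lem:forms}\ref{forms2}, there are $u\in V^\sigma_\ep$ and $u'\in V^\tau_\ep$ with $q(u,u')\neq0$. The projections of $W+\Lambda$ to $N_+$ and to $N_-$ are injective. So we can make $u$ and $u'$ orthogonal to $W+\Lambda$ by adding vectors of $N_\ep$ and of $N_{-\ep}$, respectively. These spaces lie in the two kernels of the pairing, so $q(u,u')$ is unchanged.
\end{proof}

To remove the hypothesis on Jordan blocks in Proposition \ref{prop:bal}, we absorb a unipotent factor by conjugation, a device also used in \cite{EG}.

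\begin{lemma}\label{lem:par}
Suppose that $x\in\Omega(V)$ preserves a totally isotropic subspace $T$ and acts on it by a non-scalar element $x_T\in\SL(T)$. Then $x$ induces an element $x_0\in\Omega(V_0)$, where $V_0=T^\perp/T$. If both lifts of $x_0$ are commutators in $\Spin(V_0)$, then both lifts of $x$ are commutators in $\Spin(V)$.
\end{lemma}

\begin{proof}
The stabilizer of $T$ is $U\rtimes(\operatorname{GL}(T)\times\Or(V_0))$, where $U\subset\Omega(V)$ is unipotent and $\theta$ is the determinant on $\operatorname{GL}(T)$. Write $x=u\cdot(x_T,x_0)$ with $u\in U$. The first assertion follows.

By \cite{Tho}, every non-scalar element of $\SL(T)$ is a commutator in that group, say $x_T=[y_T,z_T]$. Let $x_0=[y_0,z_0]$ in $\Omega(V_0)$, and set $y=(s^2y_T,y_0)$ and $z=(z_T,z_0)$. For all but finitely many $s\in K^*$, the element $y$ has no non-zero fixed vector in $\operatorname{Lie}(U)$. By induction along the central series, $u=[h,y]$ for some $h\in U$. Then
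$$x=[h,y][y,z]=[hyh^{-1},zh^{-1}],\qquad\lc{hyh^{-1}}{zh^{-1}}=\lc{h}{y}\,\lc{s^2y_T}{z_T}\,\lc{y_0}{z_0}.$$
\noindent The group $U$ lifts uniquely to a unipotent subgroup of $\Spin(V)$, and $\lc{h}{y}$ is the corresponding lift of $u$. Using the same $s$ for two pairs $(y_0,z_0)$ with opposite values of $\lc{y_0}{z_0}$, we obtain both lifts of $x$.
\end{proof}

We can now prove the main result of the paper.

\begin{theorem}\label{thm:main}
Let $V$ be a non-degenerate quadratic space of dimension $n$ over a number field. Suppose that $n\geq334$, or that $V$ is anisotropic and $n\geq220$. If $x\in\Omega(V)$ satisfies $\rk(1+x)\geq3$, then both lifts of $x$ are commutators in $\Spin(V)$.
\end{theorem}

\begin{proof}
Let $k_1<\dots<k_{2j}$ be the sizes that occur an odd number of times among the Jordan blocks of $x$ on $V^{(-1)}$. These sizes are odd, and their number is even because $\dim V^{(-1)}$ is even. If $j\leq1$ and $n\geq220$, the result follows from Propositions \ref{prop:bal}, \ref{prop:large}, \ref{prop:small} and \ref{prop:lift}. This covers the anisotropic case, in which every isometry is semisimple.

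Suppose that $j\geq2$, so that $k_{2j}\geq7$. For each $i\leq j$, choose a Jordan block of size $k_{2i}$, in such a way that these blocks are non-degenerate and mutually orthogonal. In the $i$-th block take the invariant subspace of dimension $t_i$, where $t_i=(k_{2i}-k_{2i-1})/2$ for $i<j$, and $t_j\in\{2,3\}$ is chosen to make $\sum t_i$ even. The sum $T$ of these subspaces is totally isotropic, and $x$ acts on it by a non-scalar element of determinant $1$.

Passing to $V_0=T^\perp/T$ shortens the $i$-th block by $2t_i$. Hence at most two sizes occur an odd number of times for $x_0$. A block of size $k_{2j-1}\geq5$ is left intact, so $\rk(1+x_0)\geq3$. Finally, $2\dim T\leq k_{2j-2}+5$ and $n\geq3k_{2j-2}+7$, which gives
$$\dim V_0\geq(2n-8)/3\geq220.$$
\noindent The first case applies to $x_0$, and Lemma \ref{lem:par} completes the proof.
\end{proof}

\section{Applications}\label{sec:appl}

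In this section we deduce the results on the Ore property. Throughout, we assume that $n\geq334$, or that $V$ is anisotropic and $n\geq220$. We begin with the elements that Theorem \ref{thm:main} leaves out.

\subsection{Elements close to \texorpdfstring{$-1$}{-1}}

\begin{proposition}\label{prop:tiny}
Suppose that \eqref{S} holds and that $x\in\Omega(V)$ has $\rho_+\in\{1,2\}$. Then both lifts of $x$ are commutators in $\Spin(V)$.
\end{proposition}

\begin{proof}
The Jordan blocks of $x$ on $V^{(-1)}$ have size at most $3$, so $x$ has a balanced factorization $\sigma\tau$. Let $N_\pm$ and $\kappa$ be as in \ref{N1}.

Let $v\nmid2$ be a finite place with $-1\in K_v^{*2}$. The Witt group of $K_v$ has exponent $2$. By Lemma \ref{lem:forms}\ref{forms1}, the class $[V^\sigma_+]-[V^\tau_+]$ therefore equals $[\Sigma]+[V]$ at $v$. By \eqref{S}, it is represented by a form of dimension at most $3$. As it lies in $I^2$, it vanishes. So $\delta$ is trivial at all such places.

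Choose $\beta\gg0$ such that $K(\sqrt\beta)$ splits $\delta$. The form $\langle1,-\beta\rangle$ takes all combinations of signs, so $\delta=(-\alpha,\beta)$ for some $\alpha\gg0$.

\claim{1} The element $-1$ is a commutator in the orthogonal group of $\langle1,\alpha,\beta,\alpha\beta\rangle$.

\pf This is the norm form of the quaternion algebra $A$ generated by anticommuting elements $i,j$ with $i^2=-\alpha$ and $j^2=-\beta$. Let $v$ be a place where $A$ ramifies. We check that $\alpha$ and $\beta$ do not generate $K_v^*/K_v^{*2}$. This is clear if $v$ is real or dyadic. Otherwise $-1\notin K_v^{*2}$, since $A$ has class $\delta=0$ at the remaining finite places. If $\alpha,\beta$ generated this group of order $4$, then one of $-\alpha,-\beta,-\alpha\beta$ would be a square, and $A$ would split at $v$.

Hence there is a non-square $t_v\in K_v^*$ with $(t_v,\alpha)=(t_v,\beta)=0$. Let $R$ be a finite set of places containing the archimedean places, the dyadic places and those where $\alpha$ or $\beta$ is not a unit. Put $t_v=1$ at the places of $R$ where $A$ splits. By Dirichlet's theorem, there is $t\in K^*$ in the square class of $t_v$ for all $v\in R$, which is a unit outside $R$ and one further prime. The reciprocity law gives $(t,\alpha)=(t,\beta)=0$. The algebra $K[T]/(T^2-t)$ embeds in $A$, and it contains elements $a,b$ of norms $\alpha,\beta$. The maps $u\mapsto iua^{-1}$ and $u\mapsto jub^{-1}$ are anticommuting isometries of $A$.

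\claim{2} The element $x$ is the commutator of a flexible pair.

\pf By \ref{N1}, embed $\kappa\langle1,\alpha,1,1,1\rangle$ in $N_+$ and $\kappa\langle\beta,\alpha\beta,1,1,1\rangle$ in $N_-$, with orthogonal bases $n_1^\pm,\dots,n_5^\pm$. Let $D$ be spanned by $n_1^\pm,n_2^\pm$, and let $\Lambda$ be spanned by the vectors $n_i^++n_i^-$ for $i=3,4,5$. The restrictions of $\sigma,\tau$ to $D^\perp$ satisfy \ref{B1}, and their obstruction is $\delta-(-\alpha,\beta)=0$. We define $y,z$ by Proposition \ref{prop:corr} on $D^\perp$, with $W=0$, and by Claim 1 on $D$. Then $[y,z]=x$.

Let $v$ be a real place where $V$ is indefinite. There is a sign $\ep$ such that $V^\sigma_\ep$ is indefinite at $v$ and is not orthogonal to $V^\tau_\ep$. If $\rho_+=2$, this follows from \ref{B3} and Lemma \ref{lem:forms}\ref{forms2}. If $\rho_+=1$, the same lemma gives $V^\sigma_-\subset V^\tau_+$, so $\ep=+$ works by \ref{B1} and \ref{B3}. Now $B_\ep$ is indefinite at $v$ by \ref{N2}. It is not orthogonal to $B'_\ep$, because the subspaces removed from $V^\sigma_\ep$ and $V^\tau_\ep$ lie in the kernels of the pairing.

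\medskip
The result follows from Proposition \ref{prop:lift}.
\end{proof}

\subsection{The Ore property for the simple groups}

\begin{theorem}\label{thm:ore}
\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item If $n$ is even and $\det q$ is a square, then every element of $\POm(V)$ is a commutator.
\item\label{ore2} If \eqref{S} holds, then every non-central element of $\Spin(V)$ is a commutator, and so is every element of $\POm(V)$.
\item In all cases, every element of $\Spin(V)$ is a product of at most two commutators.
\end{enumerate}
\end{theorem}

\begin{proof}
In (i) we have $-1\in\Omega(V)$. Since $\rho_++\rho_-\geq n$, Theorem \ref{thm:main} applies to one of $\pm x$. Part (ii) follows from Theorem \ref{thm:main} and Proposition \ref{prop:tiny}.

For (iii), we may assume that $\rk(1+x)\leq2$. Choose $x_1\in\Omega(V)$ with $\rk(1\pm x_1)\geq5$, for instance the square of a general element of $\SO(V)$. Then $\rk(1+x_1^{-1}x)=\rk(x_1+x)\geq3$, so Theorem \ref{thm:main} applies to both $x_1$ and $x_1^{-1}x$.
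\end{proof}

A sum of squares has maximal Witt index over any field containing $\sqrt{-1}$, so it satisfies \eqref{S}. In particular, we obtain:

\begin{corollary}\label{cor:sos}
Let $n\geq220$, and let $\Omega_n(\Q)$ be the group of rational rotations of Euclidean $n$-space with trivial spinor norm. Then every element $x\neq-1$ of $\Omega_n(\Q)$ is a commutator in $\Omega_n(\Q)$.
\end{corollary}

\subsection{Commutators in odd dimension}

If $n$ is odd, then $\rho_+$ is odd by the proof of Lemma \ref{lem:forms}\ref{forms2} whenever $\rho_+\leq2$. The elements of $\Omega(V)$ not covered by Theorem \ref{thm:main} are therefore those of the form $-r_e$, with $q(e)\in(\det q)K^{*2}$. Such vectors $e$ exist by \ref{F2}. The next local lemma shows that the hypothesis of Proposition \ref{prop:tiny} is the right one for these elements.

\begin{lemma}\label{lem:local}
Let $k$ be a finite extension of $\Q_p$, with $p$ odd, in which $-1$ is a square. Let $(E,q)$ be a non-degenerate quadratic space over $k$ and let $r=r_e$ be a reflection. If $-r$ is a commutator in $\Or(E)$, then $E$ is Witt equivalent to $\langle q(e)\rangle$.
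\end{lemma}

\begin{proof}
By assumption, some $y\in\Or(E)$ is conjugate to $y'=-ry$. Write $\chi_h$ for the characteristic polynomial of $h$. The formula for a rank one perturbation gives
$$\frac{\chi_{rh}(t)}{\chi_h(t)}=1+\frac{2}{q(e)}\sum_{j\geq1}q(h^je,e)\,t^{-j}.$$
\noindent We have $\chi_{y'}=\chi_y$ and $\chi_{ry'}=\chi_{-y}=\chi_{-y'}=\chi_{ry}$. Hence $q(y^je,e)=q(y'^je,e)$ for all $j$.

Put $C=k[y]e=k[y']e$ and $R=C\cap C^\perp$. Then $R^\perp/R=E_1\perp E_2$, where $E_1=C/R$ and $E_2=C^\perp/R$. The rule $h(y)e\mapsto h(y')e$, for polynomials $h$, defines an isometry $\zeta$ of $E_1$ that fixes $e$ and conjugates $y$ to $y'$. It commutes with $r$, so it also conjugates $y'$ to $y$. Thus $\zeta^2=1$ and $y\zeta y^{-1}=-r\zeta$. Let $U_\pm$ be the eigenspaces of $\zeta$ in the orthogonal complement of $e$. The fixed spaces of $\zeta$ and $-r\zeta$ are $ke\perp U_+$ and $ke\perp U_-$, so $U_+\cong U_-$. Since the Witt group of $k$ has exponent $2$, it follows that $[E_1]=\langle q(e)\rangle$.

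It remains to show that $[E_2]=0$. For an isometry $h$ and a monic irreducible self-reciprocal polynomial $P$, let $\omega_P(h)$ be the Witt class of the $P$-primary component. These classes add up to the class of the whole space. They are additive in orthogonal sums, and they are unchanged on passing from $E$ to $R^\perp/R$. They agree for $y$ and $y'$ on $E$ and on $E_1$, and hence also on $E_2$. On $E_2$ we have $y'=-y$, so there $\omega_P(y)=\omega_{P^-}(y)$, where $P^-(t)=\pm P(-t)$. The terms of $[E_2]$ thus cancel in pairs, provided that $P\neq P^-$ for all $P$.

Suppose that $P=P^-$ and let $\xi$ be a root. Then $\xi\notin k$, so $\xi^2\neq\pm1$. The automorphisms $\xi\mapsto\xi^{-1}$ and $\xi\mapsto-\xi$ make $k(\xi)$ a biquadratic extension of their fixed field $F$. The elements $a=(\xi+\xi^{-1})^2/4$ and $a-1=(\xi-\xi^{-1})^2/4$ are therefore independent in $F^*/F^{*2}$. This group has order $4$, and the Hilbert symbol on it is non-degenerate and alternating. So $(a,a-1)\neq0$. On the other hand, $(a,a-1)=(a,1-a)=0$, a contradiction.
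\end{proof}

\begin{theorem}\label{thm:odd}
Suppose that $n$ is odd. Then the simple group $\Omega(V)$ has the Ore property if and only if \eqref{S} holds. If \eqref{S} fails, an element $x\in\Omega(V)$ is a commutator if and only if $-x$ is not a reflection.
\end{theorem}

\begin{proof}
Combine Theorem \ref{thm:main} and Theorem \ref{thm:ore}\ref{ore2} with Lemma \ref{lem:local}, applied at a place where \eqref{S} fails.
\end{proof}

\end{document}
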